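\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\too}{\longrightarrow}
\newcommand{\ox}{\otimes}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rep}{\mathrm{Rep}}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
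\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\Aone}{{\mathbb A}^1}

\begin{document}

\baselineskip=15.5pt

\title[Morphisms from moduli spaces of connections]{Morphisms from moduli
spaces of connections on a compact Riemann surface are integral transforms}
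\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\cM$ be the moduli space of holomorphic $\SL(r,\CC)$--connections, or of
holomorphic $\GL(r,\CC)$--connections, on a compact Riemann surface $X$ of
genus at least two. We characterize the algebraic maps from $\cM$ to the moduli
space of flat connections, of any rank, on any smooth projective variety $Y$.
A holomorphic map is algebraic if and only if it is a direct summand of the
integral transform defined by a correspondence between a power $X^k$ and $Y$
and a local system on that correspondence. The exponent $k$ depends only on the
genus and on $r$. This is a nonabelian counterpart of the theorem that
homomorphisms of Jacobians come from correspondences.

We also prove a version for arbitrary algebraic families of flat connections
parametrized by $\cM$, with irregular singularities allowed.
\end{abstract}

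\maketitle

\section{Introduction}\label{sec:intro}

Fix a compact connected Riemann surface $X$ of genus $g\geq 2$. Throughout,
$\cM$ stands for one of two varieties: the moduli space $\cM_X$ of holomorphic
$\SL(r,\CC)$--connections on $X$, with $r\geq 2$, or the moduli space
$\widehat\cM_X$ of holomorphic $\GL(r,\CC)$--connections on $X$, with
$r\geq 1$. For a connected smooth complex projective variety $Y$, let
$\cM(Y,m)$ be the moduli space of flat connections of rank $m$ on $Y$. Its
points are the semisimple flat connections. We use the same letter for a
connection and for its local system of flat sections.

Our aim is to describe all algebraic maps $\cM\too\cM(Y,m)$. By an
\textit{integral datum of order $k$} we mean the following:
\begin{itemize}
\item a complex algebraic variety $Z$, not necessarily connected, with a
morphism $a:Z\too X^k$,
\item a morphism $b:Z\too Y^o$ to a dense Zariski open subset of $Y$, which is
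a topologically locally trivial fibration, and
\item a local system $\LL$ of finite dimensional complex vector spaces on $Z$.
\end{itemize}
Such a datum transforms a connection $E$ on $X$ into the local system
\begin{equation}\label{eq:V}
\VV(E)\,:=\,\bigoplus_j R^jb_!\bigl(\LL\ox a^*E^{\boxtimes k}\bigr)
\end{equation}
on $Y^o$. We say that the datum \textit{represents} a map
$\varphi:\cM\too\cM(Y,m)$ if, for every $E$, the restriction of $\varphi(E)$ to
$Y^o$ is a direct summand of the semisimplification of $\VV(E)$.

Inverse images, direct images under coverings and tensor operations are all
represented by integral data. So are Gauss--Manin connections with coefficients
in $E$, for example those of a Kodaira fibration that maps to $X$. Our main
result says that the construction in Eqn.\ \eqref{eq:V} accounts for every
algebraic map.

\begin{theorem}\label{thm:A}
Let $k$ be a multiple of $r$ with $k>2\dim\cM+r$. Let $Y$ be a connected smooth
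complex projective variety, and let $\varphi:\cM\too\cM(Y,m)$ be a holomorphic
map. The following are equivalent:
\begin{enumerate}
\item $\varphi$ is a morphism of algebraic varieties.
\item $\varphi$ is represented by an integral datum.
\item $\varphi$ is represented by an integral datum of order $k$ with $Z$
smooth.
\end{enumerate}
\end{theorem}

Let $M\subset\cM$ be the open subset of irreducible connections. Theorem
\ref{thm:A} is deduced from the next statement, in which $Y$ need not be
complete and no regularity at infinity is assumed.

\begin{theorem}\label{thm:B}
Let $k$ be as in Theorem \ref{thm:A}. Let $Y$ be a connected smooth complex
variety, and let $\cV$ be a coherent sheaf on $M\times Y$ with an algebraic
flat connection along $Y$. There is a holonomic $\cD$--module $\cK$ on
$X^k\times Y$ with the following property. For very general $E\in M$, each
composition factor of the connection $\cV\vert_{\{E\}\times Y}$ is a
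composition factor of
\[
\bigoplus_j\cH^j\,p_+\bigl(E^{\boxtimes k}\ox\cK\bigr),
\]
where $p:X^k\times Y\too Y$ is the projection.
\end{theorem}

Monodromy identifies $\cM$ and $\cM(Y,m)$, as complex analytic spaces, with
character varieties, and the latter are defined over $\QQ$. Automorphisms of
the field $\CC$ therefore act on the points of these spaces, by conjugating
monodromy matrices.

\begin{corollary}\label{cor:C}
Let $\varphi:\cM\too\cM(Y,m)$ be a morphism, and let $\sigma$ be an
automorphism of the field $\CC$. Then $\sigma\circ\varphi\circ\sigma^{-1}$ is
again a morphism from $\cM$ to $\cM(Y,m)$.
\end{corollary}

Biswas and Mu\~noz \cite{BM2} proved, for $g\geq3$, $r\geq2$ and
$(g,r)\neq(3,2)$, that the variety $\cM$ determines $X$, although the
underlying analytic space does not. They had earlier treated logarithmic
connections of coprime rank and degree \cite{BM1}. These results are nonabelian
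analogs of the Torelli theorem. For Jacobians, the Torelli theorem has a
companion concerning all maps: each homomorphism $\Pic^0(X)\too\Pic^0(Y)$ is
induced by a divisor on $X\times Y$. Theorem \ref{thm:A} is the nonabelian
analog of this companion statement.

Automorphisms of the moduli space of rank one connections were studied by
Baraglia, Biswas and Schaposnik \cite{BBS}, who raised the corresponding
question in higher rank. Also in rank one, Simpson \cite{Si1} described the
subvarieties that are algebraic for both the de Rham and the Betti structures.
Transforms of the form \eqref{eq:V} generalize the middle convolution of Katz
\cite{Kat}. For families of connections parametrized by an affine space, the
question of having an integral representation is discussed by Etingof and
Varchenko \cite{EV}. We know of no earlier description of the morphisms out of
$\cM$ for $r\geq2$.

The local system $\LL$ in Theorem \ref{thm:A} has to be allowed to be
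arbitrary, since every constant map is a morphism. The theorem does not say
which integral data have summands that extend from $Y^o$ to $Y$, so it does not
by itself list the morphisms to a given $\cM(Y,m)$.

The proof attaches to a coherent sheaf on $M$ a complex of $\cD$--modules on
$X^k$, by integrating it against the $k$--th external power of the universal
connection. Although $M$ is not complete, we show that the result is coherent,
up to modules which do not affect de Rham cohomology near the top degree. In
the same sense, the transform of $\cO_M$ is holonomic. Given $\cV$ and
$y\in Y$, we transform the sheaf ${\cH}om(\cV_y,\cV)$. Over the point $y$, the
identity endomorphism gives a holonomic piece of the transform. The connection
along $Y$ forces this piece to extend over $Y$, and the extension is the kernel
$\cK$.

Several ingredients are borrowed. In rank one our transform is the pull back of
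the Fourier transform of Laumon and Rothstein \cite{La2}, \cite{Ro}. In higher
rank it is suggested by the construction of Drinfeld and Laumon in the
geometric Langlands correspondence \cite{Dr}, \cite{La1}, and its degeneration
to the Fourier--Mukai transform on Hitchin fibers is the classical limit
studied in \cite{DP}. We do not use that correspondence. The exterior power
argument in Lemma \ref{lem:ev} is Deligne's (see the appendix of \cite{Dr}).
Proposition \ref{prop:pure} is a relative variant of the purity theorem of
Gabber and Kashiwara.

Section \ref{sec:conj} contains the proof of Corollary \ref{cor:C}, and a
result on the pairs of Riemann surfaces for which a given map of character
varieties is algebraic.

\section{Preliminaries}\label{sec:prelim}

The variety $\cM$ is irreducible, normal and quasiprojective \cite{Si2}. Its
dense open subset $M$ is smooth. We write $\dim M=2n$, so that
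$n=(r^2-1)(g-1)$ for $\cM_X$ and $n=r^2(g-1)+1$ for $\widehat\cM_X$. Fix a
point $x_0\in X$ and an integer $k$ with
\begin{equation}\label{eq:k}
r\mid k,\qquad k>4n+r.
\end{equation}
In both cases this implies that $k>2r^2(g-1)$. Put
\[
S\,:=\,X^k .
\]
A property holds for \textit{very general} $E\in M$ if it holds outside a
countable union of proper closed subvarieties.

\subsection{The Hodge moduli space}

A \textit{$\lambda$--connection} on a vector bundle $E$ of rank $r$ and degree
zero is an operator $\nabla:E\too E\ox K_X$ with
$\nabla(fs)=f\nabla s+\lambda\,s\ox df$. In the case of $\SL(r,\CC)$ we impose
the closed condition that its determinant be isomorphic to
$(\cO_X,\lambda d)$. Semistable $\lambda$--connections have a quasiprojective
moduli space over the $\lambda$--line $\Aone$, on which $\CC^*$ acts by scaling
$\lambda$ and $\nabla$ \cite{Si3}. For a variety or a sheaf over $\Aone$, the
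subscripts $0$ and $1$ denote the restrictions to $\lambda=0$ and $\lambda=1$.

For $\lambda=0$ we get Higgs bundles. Their characteristic polynomials form a
vector space of dimension $n$. Let $B$ be the nonempty open subset of
polynomials $\chi$ whose spectral curve $\Sigma_\chi\subset T^*X$ is smooth.
Such a curve is irreducible, of genus $r^2(g-1)+1$. The Higgs bundles with
characteristic polynomial $\chi\in B$ are stable, and they are direct images of
line bundles on $\Sigma_\chi$. They form a subvariety $A_\chi$ of a component
of $\Pic(\Sigma_\chi)$, which is a translate of an abelian variety of dimension
$n$, namely the Jacobian or the Prym variety \cite{Hi}, \cite{BNR}.

Let $H$ be the open subset of the moduli space that consists of the irreducible
$\lambda$--connections with $\lambda\neq0$ and of the Higgs bundles with
characteristic polynomial in $B$. It is irreducible and smooth over $\Aone$,
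and $H_1=M$. Let $P\too H$ be the moduli space of these objects together with a
nonzero vector in $E_{x_0}$. It is a ${\mathbb P}^{r-1}$--fibration, and it is
a fine moduli space. Let $\cE$ be the universal $\lambda$--connection on
$P\times X$. It is $\CC^*$--equivariant. Scalar automorphisms act trivially on
\begin{equation}\label{eq:U}
\cU\,:=\,\cE^{\boxtimes k}\ox(\det\cE_{x_0})^{-k/r}.
\end{equation}
Hence $\cU$ descends to a vector bundle on $H\times S$, denoted by the same
letter. It has a flat $\lambda$--connection along $S$, and it is equivariant
for $\CC^*$ and for the symmetric group ${\mathfrak S}_k$.

\subsection{$\cD$--modules}

All $\cD$--modules are algebraic, quasicoherent and countably generated. The
characteristic variety of a coherent module $\cN$ is denoted by $\Ch(\cN)$.

\begin{remark}\label{rem:ext}
We recall some facts about a coherent $\cD$--module $\cN$ on a smooth variety
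of dimension $d$; see \cite[Sec.\ 2.6 and App.\ D]{HTT}. On an affine open
subset, $\cN$ has projective dimension at most $d$. For any good filtration,
the characteristic variety of ${\cE}xt^j(\cN,\cD)$ is contained in the support
of ${\cE}xt^j(\gr\cN,\gr\cD)$. The module ${\cE}xt^d(\cN,\cD)$ is holonomic.

If this last module is nonzero, then dualizing the map from the dual complex of
$\cN$ to its top cohomology gives a nonzero map from a holonomic module to
$\cN$. So if $\cN$ has no nonzero holonomic submodule, then
${\cE}xt^j(\cN,\cD)=0$ for all $j\geq d$.
\end{remark}

\begin{remark}\label{rem:micro}
Take $\xi\in T^*S$, and an affine open subset $U\subset S$ containing its base
point. Let $Q_\xi$ be the ring of germs of microdifferential operators at
$\xi$. It is left and right Noetherian, and it is flat over $\cD(U)$ on both
sides. So
\[
\mu_\xi(\cN)\,:=\,Q_\xi\ox_{\cD(U)}\cN(U)
\]
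is an exact functor of the $\cD_S$--module $\cN$. If $\cN$ is coherent, then
$\mu_\xi(\cN)\neq0$ if and only if $\xi\in\Ch(\cN)$. See
\cite[Ch.\ 7]{Kas} or \cite[Ch.\ VIII]{Bj}.
\end{remark}

Let $\cR_S=\bigoplus_j\lambda^jF_j\cD_S$ be the Rees algebra of the order
filtration. Let $W$ be a variety with an action of $\CC^*$ and an equivariant
morphism $\lambda:W\too\Aone$. An \textit{$\cR_S$--module on $W$} will mean an
equivariant coherent module $\cG$ over $\cO_W\ox_{\CC[\lambda]}\cR_S$. For
example, $\cU$ is an $\cR_S$--module on $H$. The quotient
$\cG_0=\cG/\lambda\cG$ is a coherent sheaf on $W_0\times T^*S$, and we denote
its support by $\Ch(\cG)$. The same terms are used with $X$ in place of $S$.

\begin{lemma}\label{lem:rees}
Suppose that $W$ is projective over $\Aone$, and let $\cG$ be an
$\cR_S$--module on $W$ without $\lambda$--torsion. The $i$--th direct image of
$\cG_1$ on $S$ is a coherent $\cD_S$--module. Its characteristic variety is
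contained in the support of the $i$--th direct image of $\cG_0$ on $T^*S$.
\end{lemma}

\begin{proof}
The module $\cG$ is a quotient of a module induced from a coherent sheaf on
$W\times S$, and the direct images of an induced module are induced from
coherent sheaves. By descending induction on $i$, the $i$--th direct image
$\cG^i$ of $\cG$ is a coherent graded $\cR_S$--module. The family is trivial
over $\CC^*$, so $\cG^i/(\lambda-1)\cG^i$ is the $i$--th direct image of
$\cG_1$. The grading gives it a good filtration whose graded module is a
quotient of $\cG^i/\lambda\cG^i$. Since $\lambda$ is injective on $\cG$, this
last module embeds in the $i$--th direct image of $\cG_0$.
\end{proof}

For $E\in M$ and a bounded complex $\cC$ of $\cD_S$--modules, put
\begin{equation}\label{eq:h}
H^j_E(\cC)\,:=\,{\mathbb H}^j\bigl(S,\,\DR(\cC\ox(E^*)^{\boxtimes k})\bigr),
\qquad h_E(\cC)\,:=\,H^{2k}_E(\cC).
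\end{equation}
Here the algebraic de Rham complex of a module is placed in degrees
$0,\dots,k$. These functors commute with filtered direct limits of modules.
Since $E$ is irreducible, $h_E(E^{\boxtimes k})=\CC$.

\section{A compactification of the moduli space}\label{sec:comp}

We extend $\cU$ to a compactification in such a way that the boundary has
little contact with the smooth spectral curves.

\begin{proposition}\label{prop:comp}
There exist
\begin{itemize}
\item a smooth irreducible $\CC^*$--variety $W$, projective over $\Aone$, and
an invariant divisor $\Delta\subset W$ with complement $V$,
\item an equivariant proper morphism $\pi:V\too H$ over $\Aone$ with
$R\pi_*\cO_V=\cO_H$, and
\item an $\cR_S$--module $\cG$ on $W$ with $\cG\vert_V=\pi^*\cU$,
\end{itemize}
such that the image $\Xi\subset T^*S$ of $\Ch(\cG)\cap(\Delta_0\times T^*S)$ is
a closed subset with
\begin{equation}\label{eq:dim}
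\dim\bigl(\Xi\cap\Sigma_\chi^k\bigr)\,\leq\,2n+r-1
\qquad\text{for all }\chi\in B.
\end{equation}
\end{proposition}

\begin{proof}
By \cite{Su}, the variety $P$ is an invariant dense open subset of a
$\CC^*$--variety $\overline P$ which is projective over $\Aone$. Choose a
linearized ample line bundle $\cL$ on $\overline P$, a line bundle $N$ on $X$,
and nonzero eigensections $s_1,\dots,s_l$ which generate
$\cE\ox(\cL\boxtimes N)$ over $P\times X$. Fix a nonempty affine open subset
$U\subset X$ with a trivialization of $N$ and a nowhere vanishing vector field.
Over $U$, we write $\nabla$ for the covariant derivative along this vector
field, and $\eta$ for the corresponding fiber coordinate on $T^*U$.

Since $\cE$ has rank $r$, over the generic point of $P_1$ there are nontrivial
relations
\begin{equation}\label{eq:rel}
\sum_{i=0}^r c_{\alpha,i}\,\nabla^is_\alpha\,=\,0,\qquad 1\leq\alpha\leq l.
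\end{equation}
After clearing denominators, $c_{\alpha,i}\in\CC(P_1)\ox\Lambda$ for a finite
dimensional subspace $\Lambda\subset\cO(U)$. The action of $\CC^*$ extends
these relations to the generic point of $P$. They define equivariant rational
maps $c_\alpha:P\dashrightarrow{\mathbb P}(\Lambda^{r+1})$.

Choose an equivariant projective birational morphism $W\too\overline P$ such
that $W$ is smooth, each $c_\alpha$ is a morphism on $W$, and the complement
$\Delta$ of the inverse image $V$ of $P$ is a divisor. Let $\pi$ be the
composition $V\too P\too H$. The first map is a proper birational morphism of
smooth varieties, and the second is a ${\mathbb P}^{r-1}$--fibration, so
$R\pi_*\cO_V=\cO_H$. Note that $\dim W_0=2n+r-1$.

Let $j:V\too W$ be the inclusion. Let $\cQ\subset j_*(\cE\vert_V)$ be the
$\cR_X$--module on $W$ generated by the images of $\cL^{-1}\boxtimes N^{-1}$
under the $s_\alpha$. Then $\cQ\vert_V=\cE\vert_V$. The sheaf $\cQ$ is
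torsionfree over $W$. Hence Eqn.\ \eqref{eq:rel} holds in $\cQ$, locally on
$W$, with coefficients in $\cO_W\ox\Lambda$ that do not all vanish at any point
of $W$. For $w\in W_0$, let $C_w\subset T^*X$ be the fiber of $\Ch(\cQ)$ over
$w$. It follows that the part of $C_w$ over $U$ is contained in the union of
the curves
\begin{equation}\label{eq:curves}
\sum_{i=0}^r c_{\alpha,i}(w)\,\eta^i\,=\,0,\qquad 1\leq\alpha\leq l.
\end{equation}

We claim that $C_w\cap\Sigma_\chi$ is finite for all $w\in\Delta_0$ and
$\chi\in B$.

Suppose not. Since $\Sigma_\chi$ is irreducible, its part over $U$ lies in one
of the curves in Eqn.\ \eqref{eq:curves}. As $\chi$ is monic of degree $r$, for
this index $\alpha$ we have $c_{\alpha,r}(w)\neq0$, and the left side of Eqn.\
\eqref{eq:curves} equals $c_{\alpha,r}(w)\chi$. Put $O=\CC[[t]]$ and
$F=\CC((t))$. Choose an arc $\operatorname{Spec}O\too W$ centered at $w$, whose
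generic point lies in the dense open subset of $V$ where $\lambda\neq0$ and
$s_\alpha$ is not identically zero on $X$. We obtain an irreducible
$\lambda$--connection $E_F$ on $X_F$, with $\lambda\in tO$. By irreducibility,
\[
s_\alpha,\ \nabla s_\alpha,\ \dots,\ \nabla^{r-1}s_\alpha
\]
is a basis of $E_F$ at the generic point of $X_F$.

Let $O'$ be the local ring of $X_O$ at the generic point of the closed fiber.
The coefficient $c_{\alpha,r}$ is a unit of $O'$. By Eqn.\ \eqref{eq:rel}, the
$O'$--lattice spanned by the above basis is preserved by $\nabla$, and the
reduction of $\nabla$ modulo $t$ has characteristic polynomial $\chi$. The
bundle $E_F$ and this lattice define a reflexive sheaf on the regular
two--dimensional scheme $X_O$, which is therefore a vector bundle. The operator
$\nabla$ is regular on it in codimension one, hence everywhere. The closed
fiber is a Higgs bundle with characteristic polynomial $\chi$. So the map
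$\operatorname{Spec}F\too H$ extends to $\operatorname{Spec}O$. Since $\pi$ is
proper, the map $\operatorname{Spec}F\too V$ also extends to
$\operatorname{Spec}O$. As $W$ is separated, we get $w\in V$. This
contradiction proves the claim.

Let $\cG$ be the tensor product, over $\cO_W$, of the $k$ pull backs of $\cQ$
to $W\times S$ and of a linearized line bundle on $W$ which extends
$(\det\cE_{x_0})^{-k/r}$. Then $\cG\vert_V=\pi^*\cU$, and the fiber of
$\Ch(\cG)$ over $w$ is $C_w^k$. The set $\Xi$ is closed because $\Delta_0$ is
complete. By the claim, $\Xi\cap\Sigma_\chi^k$ is the image of a variety which
is quasifinite over $\Delta_0$. This gives Eqn.\ \eqref{eq:dim}.
\end{proof}

We fix $W$, $\cG$ and $\Xi$ as in Proposition \ref{prop:comp}.

\begin{definition}\label{def:neg}
A $\cD_S$--module is \textit{negligible} if each coherent submodule $\cP$ of it
satisfies $\Ch(\cP)\subset\Xi$. It is \textit{almost holonomic} if each
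coherent submodule $\cP$ satisfies $\dim(\Ch(\cP)\setminus\Xi)\leq k$.
\end{definition}

Both classes are closed under subquotients, extensions and filtered direct
limits. By Remark \ref{rem:micro}, a module is negligible if and only if it is
annihilated by $\mu_\xi$ for all $\xi\notin\Xi$.

\begin{lemma}\label{lem:van}
Let $\cN$ be a negligible $\cD_S$--module. For very general $E\in M$, we have
$H^j_E(\cN)=0$ for all $j\geq2k-2n-1$.
\end{lemma}

\begin{proof}
Since $\cN$ is a countable union of coherent submodules, we may assume that it
is coherent. Let $\widetilde\cN$ be the Rees module of a good filtration. It is
flat over $\CC[\lambda]$. Put $\cE'=(\cE^*)^{\boxtimes k}$. Form the de Rham
complex along $S$ of the $\lambda$--connection $\widetilde\cN\ox\cE'$ on
$P\times S$, and let $\cC$ be its derived direct image on $P$. The formation of
$\cC$ commutes with passage to fibers.

The complex $\cC$ has coherent cohomology sheaves. Indeed, $\widetilde\cN$ has
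a left resolution by modules $\cR_S\ox_{\cO_S}\cF$, where $\cF$ is a vector
bundle on $S$, and for such a module the de Rham complex is quasi--isomorphic
to $(\Omega^k_S\ox\cF\ox\cE')[-k]$.

Take a point of $P_0$ lying over $\chi\in B$, and let $(E_0,\theta)$ be the
corresponding Higgs bundle. Over this point, the de Rham complex is a complex
of coherent sheaves on $T^*S$, in degrees $0,\dots,k$. Locally it is the Koszul
complex of the commuting operators $\eta_i-\theta_i^*$ on
$\gr\cN\ox(E_0^*)^{\boxtimes k}$, where the index $i$ refers to the $i$--th
factor of $S$. It is exact outside $\Ch(\cN)\cap\Sigma_\chi^k$. By Eqn.\
\eqref{eq:dim}, its hypercohomology vanishes in degrees greater than
$k+2n+r-1$.

By semicontinuity, the same vanishing holds on a nonempty open subset of $P$.
This subset is $\CC^*$--invariant, so it meets $P_1$. Finally,
$2k-2n-1>k+2n+r-1$ by Eqn.\ \eqref{eq:k}.
\end{proof}

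\section{The transform of a coherent sheaf}\label{sec:transform}

In this section and the next, $Y$ is a connected smooth affine variety. We
regard sheaves on $S\times Y$ as sheaves on $S$ by taking the direct image. In
particular, Definition \ref{def:neg} applies to modules over
$\cD_S\boxtimes\cO_Y$.

\begin{definition}
A $\cD_S\boxtimes\cO_Y$--module is \textit{almost finite} if it has a coherent
$\cD_S\boxtimes\cO_Y$--submodule with negligible quotient.
\end{definition}

The sheaf $\cD_S\boxtimes\cO_Y$ is Noetherian, so this class is closed under
subquotients and extensions.

Let $q:M\times S\times Y\too S\times Y$ be the projection. For a coherent sheaf
$\cF$ on $M\times Y$, define
\[
T(\cF)\,:=\,Rq_*(\cU_1\ox\cF),\qquad T^i(\cF)\,:=\,R^iq_*(\cU_1\ox\cF).
\]
We compute $T(\cF)$ by the \v{C}ech complex of a finite affine covering of $M$.
It is a complex of $\cD_S\boxtimes\cO_Y$--modules, with cohomology in degrees
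$0,\dots,2n$. If $\cF$ has a flat connection along $Y$, it is a complex of
$\cD_{S\times Y}$--modules. Taking $Y$ to be a point, we get the transform of a
coherent sheaf on $M$.

\begin{proposition}\label{prop:finite}
For each coherent sheaf $\cF$ on $M\times Y$, the modules $T^i(\cF)$ are almost
finite.
\end{proposition}

\begin{proof}
By the projection formula, $T(\cF)$ is the direct image of
$\pi^*\cU_1\ox L\pi^*\cF$ from $V_1\times S\times Y$. The complex $L\pi^*\cF$
is bounded, since $M$ is smooth. So it suffices to treat the direct images of
$\pi^*\cU_1\ox\cF'$, where $\cF'$ is a coherent sheaf on $V_1\times Y$.

The inclusion $j:V_1\too W_1$ is affine. We may therefore replace this sheaf by
$\cJ:=j_*(\pi^*\cU_1\ox\cF')$. Extend $\cF'$ to a coherent sheaf $\overline\cF$
on $W_1\times Y$, and let $\cJ'\subset\cJ$ be the image of
$\cG_1\ox\overline\cF$. Since $W_1$ is projective, the direct images of $\cJ'$
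are coherent over $\cD_S\boxtimes\cO_Y$, as in the proof of Lemma
\ref{lem:rees}. It remains to show that the direct images of $\cJ/\cJ'$ are
negligible.

The sheaf $\cJ$ is the union of the subsheaves $\cJ'(l\Delta_1)$, $l\geq0$.
Each $\cJ'(l\Delta_1)/\cJ'((l-1)\Delta_1)$ is a quotient of
$\cG_1\ox\overline\cF(l\Delta_1)\vert_{\Delta_1\times Y}$. The direct image of
$\overline\cF(l\Delta_1)\vert_{\Delta_1\times Y}$ on $\Delta_1$ is a union of
coherent sheaves. So it is enough to consider a quotient $\cJ''$ of
$\cG_1\ox\cH$, where $\cH$ is a coherent sheaf on $\Delta_1$.

Extend $\cH$ to an equivariant coherent sheaf $\widetilde\cH$ on $\Delta$. Let
$\cG''$ be the image of $\cG\ox\widetilde\cH$ in
$\cJ''[\lambda,\lambda^{-1}]$. This is an $\cR_S$--module on $W$ without
$\lambda$--torsion. We have $\cG''_1=\cJ''$ and
\[
\Ch(\cG'')\,\subset\,\Ch(\cG)\cap(\Delta_0\times T^*S).
\]
By Lemma \ref{lem:rees}, the characteristic varieties of the direct images of
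$\cJ''$ are contained in $\Xi$.
\end{proof}

\begin{proposition}\label{prop:hol}
The modules $T^i(\cO_M)$ are almost holonomic.
\end{proposition}

\begin{proof}
Let $\cG'$ be the quotient of $\cG$ by its largest submodule supported on
$\Delta$. It has no $\lambda$--torsion. The preceding proof, with
$\overline\cF=\cO_{W_1}$, shows that the $i$--th direct image of $\cG'_1$ maps
to $T^i(\cO_M)$ with negligible kernel and cokernel. By Lemma \ref{lem:rees},
it suffices to prove that, outside $\Xi$, the direct images of $\cG'_0$ on
$T^*S$ are supported in dimension at most $k$.

Over the complement of $\Xi$, the support of $\cG'_0$ does not meet $\Delta_0$.
From $R\pi_*\cO_V=\cO_H$ we get $R\pi_*\cO_{V_0}=\cO_{H_0}$. So, outside $\Xi$,
the direct images of $\cG'_0$ are those of the sheaf $\cU_0$ on
$H_0\times T^*S$.

Consider the variety
\[
I\,:=\,\{(\chi,\xi_1,\dots,\xi_k)\,\mid\,\chi\in B,\ \xi_i\in\Sigma_\chi\}.
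\]
The sheaf $\cU_0$ is the direct image of a line bundle on $H_0\times_BI$. The
fiber of the smooth proper map $H_0\times_BI\too I$ over
$(\chi,\xi_1,\dots,\xi_k)$ is $A_\chi$. Let $f:\Sigma_\chi\too X$ be the
projection. By Eqn.\ \eqref{eq:U}, the restriction of our line bundle to this
fiber is the image of the degree zero divisor class
\[
\xi_1+\dots+\xi_k-\frac{k}{r}\,f^*x_0
\]
under the homomorphism $\Pic^0(\Sigma_\chi)\too\Pic^0(A_\chi)$ given by
autoduality and restriction. This homomorphism is surjective.

Since $k>2r^2(g-1)=2\,\mathrm{genus}(\Sigma_\chi)-2$, the Abel--Jacobi map of
the $k$--th symmetric product of $\Sigma_\chi$ is a projective bundle. Hence
all fibers of the resulting map $\Sigma_\chi^k\too\Pic^0(A_\chi)$ have
dimension $k-n$. As $\dim B=n$, the closed subset $I'\subset I$ over which the
restricted line bundle is trivial has dimension $k$. A nontrivial line bundle
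in $\Pic^0$ of an abelian variety has no cohomology \cite[\S8]{Mu}. Therefore
the derived direct image of our line bundle on $I$ is supported on $I'$. The
direct images of $\cU_0$ on $T^*S$ are then supported on the closure of the
image of $I'$.
\end{proof}

Take $E\in M$, and trivialize the line $\det E_{x_0}$. For a coherent sheaf
$\cF$ on $M\times Y$, write $\cF_E=\cF\vert_{\{E\}\times Y}$. Restriction to
the point $E$ defines a morphism $T(\cF)\too E^{\boxtimes k}\boxtimes\cF_E$.
Applying the functor $h_E$ of Eqn.\ \eqref{eq:h}, we get a homomorphism
\begin{equation}\label{eq:ev}
\ev\,:\,h_E(T(\cF))\,\too\,\cF_E .
\end{equation}
It is functorial in $\cF$. It is compatible with connections along $Y$, and
with restriction to points of $Y$.

\begin{lemma}\label{lem:ev}
For each $E\in M$, the map $\ev:h_E(T(\cO_M))\too\CC$ is surjective.
\end{lemma}

\begin{proof}
Let $\cC$ be the derived direct image on $M$ of the de Rham complex, along $S$,
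of $\cU_1\ox(E^*)^{\boxtimes k}$. It is a perfect complex in degrees at most
$2k$, and $h_E(T(\cO_M))={\mathbb H}^{2k}(M,\cC)$. Let $\cC'$ be the direct
summand of ${\mathfrak S}_k$--invariants in $\cC$. By the K\"unneth formula,
the cohomology of the derived fiber of $\cC'$ at $E'\in M$ is the graded
symmetric power
\[
\operatorname{Sym}^kH^*(X,\,E'\ox E^*),
\]
where the cohomology is that of the local system.

If $E'\neq E$, then $H^0$ and $H^2$ vanish, while $H^1$ has dimension
$2r^2(g-1)<k$. The graded symmetric power is then $\bigwedge^kH^1=0$. So $\cC'$
is supported at the point $E$, and
${\mathbb H}^{2k}(M,\cC')=H^0(M,\cH^{2k}(\cC'))$. This space surjects onto the
fiber of $\cH^{2k}(\cC')$ at $E$, which is
$\operatorname{Sym}^kH^2(X,\End E)=\CC$.
\end{proof}

\section{Holonomic submodules in a family}\label{sec:family}

Fix a point $y$ of the smooth affine variety $Y$, and put $e=\dim Y$. Assume
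that $Y$ has \'etale coordinates $t_1,\dots,t_e$ whose only common zero is $y$.
Let $\partial_1,\dots,\partial_e$ be the dual vector fields. For a module $N$
over $\cO(Y)$, we write $N_y=N/(t_1,\dots,t_e)N$. The derived fiber of a
complex $\cC$ is written $\cC\ox^L\CC_y$.

\begin{lemma}\label{lem:alg}
Let $Q$ be a left and right Noetherian $\CC$--algebra. Put $R=Q\ox\cO(Y)$ and
$D=Q\ox\cD(Y)$. Let $N$ be a $D$--module which is finitely generated over $R$.
\begin{enumerate}
\item $\operatorname{Tor}^{\cO(Y)}_j(N,\CC_y)=0$ for all $j>0$.
\item If $\Ext^j_D(N,D)=0$ for all $j\geq k+e$, then $\Ext^j_Q(N_y,Q)=0$ for
all $j\geq k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $R$ is Noetherian by the Hilbert basis theorem. So the submodule $N'$
of elements killed by a power of $t_1$ is killed by a single power $t_1^l$. It
is preserved by $\partial_1$, and $[\partial_1,t_1^l]=lt_1^{l-1}$. Descending
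on $l$, we get $N'=0$. The operators $\partial_2,\dots,\partial_e$ act on
$N/t_1N$, so the argument can be repeated. Thus the Koszul complex of
$t_1,\dots,t_e$ on $N$ is a resolution of $N_y$, which proves (1).

The $D$--module $D\ox_RN$ has the commuting endomorphisms
\[
u\ox v\,\longmapsto\,u\partial_i\ox v-u\ox\partial_iv,\qquad1\leq i\leq e.
\]
Their Koszul complex is the Spencer resolution of $N$. We have
\[
\Ext^j_D(D\ox_RN,\,D)\,=\,\Ext^j_R(N,R)\ox_RD\,=\,
\Ext^j_R(N,R)\ox_\CC\CC[\partial_1,\dots,\partial_e].
\]
On this space, the $i$--th endomorphism acts as multiplication by $\partial_i$
plus an operator which does not raise the degree in
$\partial_1,\dots,\partial_e$. Filtering by this degree, we see that the Koszul
cohomology is concentrated in degree $e$, where it equals $\Ext^j_R(N,R)$.
Hence
\[
\Ext^{j+e}_D(N,D)\,\cong\,\Ext^j_R(N,R).
\]
Under the hypothesis of (2), the complex $R\Hom_R(N,R)$ thus has cohomology
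only in degrees less than $k$. The same is then true of its derived fiber at
$y$. Resolving $N$ by finitely generated free $R$--modules and using (1), we
find that this derived fiber is $R\Hom_Q(N_y,Q)$.
\end{proof}

The next proposition says that, up to negligible modules, a holonomic submodule
of a single fiber extends over $Y$.

\begin{proposition}\label{prop:pure}
Let $\cN$ be a $\cD_{S\times Y}$--module which is almost finite.
\begin{enumerate}
\item The $\cD_S$--modules $\operatorname{Tor}_j^{\cO(Y)}(\cN,\CC_y)$, $j>0$,
are negligible.
\item There is a holonomic $\cD_{S\times Y}$--submodule $\cK\subset\cN$ such
that each almost holonomic submodule of $(\cN/\cK)_y$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\xi\notin\Xi$, the module $\mu_\xi(\cN)$ over $Q_\xi\ox\cD(Y)$ is finitely
generated over $Q_\xi\ox\cO(Y)$. Since $\mu_\xi$ is exact, (1) follows from
Lemma \ref{lem:alg}(1).

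Choose a coherent $\cD_{S\times Y}$--submodule $\cN'\subset\cN$ with negligible
quotient. Let $\cK$ be the largest holonomic submodule of $\cN'$. Then
$\cN'/\cK$ has no nonzero holonomic submodule. By Remark \ref{rem:ext},
\[
{\cE}xt^j(\cN'/\cK,\,\cD_{S\times Y})\,=\,0\qquad\text{for all }j\geq k+e.
\]
Fix $\xi\notin\Xi$, and put $Q=Q_\xi$ and
$N=\mu_\xi(\cN/\cK)=\mu_\xi(\cN'/\cK)$. By the flatness in Remark
\ref{rem:micro}, the module $N$ satisfies the hypothesis of Lemma
\ref{lem:alg}(2). Consequently $\Ext^k_Q(N_y,Q)=0$.

Let $\cP\subset(\cN/\cK)_y$ be a coherent submodule with
$\dim(\Ch(\cP)\setminus\Xi)\leq k$. We must show that the submodule
$\mu_\xi(\cP)$ of $N_y$ is zero. Both $\mu_\xi(\cP)$ and $N_y/\mu_\xi(\cP)$ are
finitely generated over $Q$, so they are obtained by applying $\mu_\xi$ to
coherent $\cD_S$--modules. Hence they have resolutions of length $k$ by
finitely generated projective $Q$--modules. In particular,
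$\Ext^k_Q(N_y,Q)$ surjects onto $\Ext^k_Q(\mu_\xi(\cP),Q)$, and therefore
\[
\Ext^j_Q(\mu_\xi(\cP),\,Q)\,=\,0\qquad\text{for all }j\geq k.
\]
Near $\xi$, the support of $\gr\cP$ has codimension at least $k$ in the smooth
variety $T^*S$. So ${\cE}xt^j(\gr\cP,\gr\cD_S)$ vanishes near $\xi$ for $j<k$.
By Remarks \ref{rem:ext} and \ref{rem:micro}, the groups
$\Ext^j_Q(\mu_\xi(\cP),Q)$ vanish for $j<k$ as well. Biduality now gives
$\mu_\xi(\cP)=0$.
\end{proof}

A morphism of bounded complexes of $\cD_S$--modules will be called an
\textit{almost isomorphism} if the maps which it induces on cohomology modules
have negligible kernels and cokernels.

\begin{lemma}\label{lem:h}
Consider bounded complexes with cohomology in degrees at most $2n$.
\begin{enumerate}
\item If $u$ is an almost isomorphism between two such complexes, then $h_E(u)$
is an isomorphism for very general $E$.
\item Let $\cC$ be such a complex of $\cD_{S\times Y}$--modules, with almost
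finite cohomology. For very general $E$, the $\cD_Y$--module $h_E(\cC)$ is a
vector bundle with a flat connection, and $h_E(\cC)_y=h_E(\cC\ox^L\CC_y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone of $u$ has negligible cohomology in degrees at most $2n$. By Lemma
\ref{lem:van}, it is annihilated by $H^{2k-1}_E$ and $H^{2k}_E$. This proves
(1).

For a coherent $\cD_S\boxtimes\cO_Y$--module $\cN$, each $H^j_E(\cN)$ is
finitely generated over $\cO(Y)$; this is seen by resolving $\cN$ by induced
modules. By Lemma \ref{lem:van}, the same holds for an almost finite module if
$j\geq2k-2n$. So $H^j_E(\cC)$ is finitely generated over $\cO(Y)$ for all
$j\geq2k$. These modules carry flat connections, hence they are locally free.
They vanish for large $j$. Base change therefore holds in all degrees
$j\geq2k$.
\end{proof}

\section{Representability theorems}\label{sec:main}

We first prove the statement about families, and then the one about morphisms.

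\begin{proof}[Proof of Theorem \ref{thm:B}]
It suffices to prove the theorem over a dense open subset of $Y$. Indeed, a
holonomic kernel can be extended by taking its direct image, and an irreducible
connection on $Y$ is the only simple $\cD_Y$--module extending its restriction.
So we may assume that $(Y,y)$ is as in Section \ref{sec:family}. We will prove
the statement with $(E^*)^{\boxtimes k}$ in place of $E^{\boxtimes k}$. The
theorem follows on applying this to the pull back of $\cV$ by the involution
$E\longmapsto E^*$ of $M$.

\medskip
\noindent\textit{The kernel.}
Let $\cV_y$ be the restriction of $\cV$ to $M\times\{y\}$, and put
\[
\cF\,:=\,{\cH}om(\cV_y\boxtimes\cO_Y,\,\cV).
\]
This is a coherent sheaf on $M\times Y$ with a flat connection along $Y$. By
Lemma \ref{lem:alg}(1), applied to the coordinate rings of affine open subsets
of $M$, restriction to $M\times\{y\}$ is exact on such sheaves. Using local
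presentations of $\cV_y$, we get $\cF_y={\cE}nd(\cV_y)$. There are
homomorphisms
\[
\iota:\cO_M\too\cF_y,\qquad\tr:\cF_y\too\cO_M,
\]
given by the identity endomorphism and by the trace. The trace is taken on the
torsionfree quotient of $\cV_y$. It is regular on $M$, because that quotient is
locally free in codimension one.

Put $\cT=T(\cF)$ and $\cT^i=T^i(\cF)$. By Proposition \ref{prop:finite}, each
$\cT^i$ is almost finite. Let $\cK^i\subset\cT^i$ be a holonomic submodule as
in Proposition \ref{prop:pure}(2), and define
\[
\cK\,:=\,\bigoplus_{i=0}^{2n}\cK^i .
\]

\medskip
\noindent\textit{The fiber at $y$.}
We have $\cT\ox^L\CC_y=T(\cF_y)$. Let $\tau$ denote the canonical truncation.
By Proposition \ref{prop:pure}(1), the natural maps
\begin{equation}\label{eq:almost}
(\tau_{\leq i}\cT)\ox^L\CC_y\too\tau_{\leq i}T(\cF_y),\qquad
\beta_i:(\cT^i)_y\too T^i(\cF_y)
\end{equation}
are almost isomorphisms. So is $\cN\ox^L\CC_y\too\cN_y$, when $\cN$ is $\cT^i$
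or $\cT^i/\cK^i$.

Let $\cP^i\subset T^i(\cF_y)$ be the image of $T^i(\iota)$. By Proposition
\ref{prop:hol}, it is almost holonomic. The map
$\beta_i^{-1}(\cP^i)\too\cP^i$ is an almost isomorphism, so
$\beta_i^{-1}(\cP^i)$ is almost holonomic too. By the choice of $\cK^i$,
\begin{equation}\label{eq:key}
\text{the image of $\beta_i^{-1}(\cP^i)$ in $(\cT^i/\cK^i)_y$ is negligible.}
\end{equation}

These modules and morphisms are finite in number, and they do not depend on
$E$. Take $E\in M$ very general, so that Lemmas \ref{lem:van} and \ref{lem:h}
apply to all of them, and so that $\cV_y$ is locally free near $E$. Write
$h=h_E$. Let $L$ be the fiber at $y$ of the flat bundle $\cV_E$. Then
$\cF_E=\cV_E\ox L^*$, and its fiber at $y$ is $\End(L)$.

By Lemma \ref{lem:ev}, there is a smallest integer $i$ for which the map
\[
\ev\,:\,h(\tau_{\leq i}T(\cO_M))\,\too\,\CC
\]
is nonzero, and $0\leq i\leq2n$. Choose an element $v$ with $\ev(v)=1$. In the
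flat bundle $h(\tau_{\leq i}\cT)$, consider the flat subbundles
\[
\begin{aligned}
F'\,&:=\,\operatorname{image}\bigl(h(\tau_{\leq i-1}\cT)\too
h(\tau_{\leq i}\cT)\bigr),\\
F\,&:=\,\operatorname{kernel}\bigl(h(\tau_{\leq i}\cT)\too
h((\cT^i/\cK^i)[-i])\bigr).
\end{aligned}
\]
The first is the kernel of $h(\tau_{\leq i}\cT)\too h(\cT^i[-i])$. Hence
$F'\subset F$, and $F/F'$ embeds in the image of $h(\cK^i[-i])$ in
$h(\cT^i[-i])$. Let $G'\subset G\subset\cF_E$ be the images of $F'$ and $F$
under the map in Eqn.\ \eqref{eq:ev}. Then
\begin{equation}\label{eq:subq}
G/G'\ \text{ is a subquotient of }\ h(\cK^i[-i])=
\cH^{k-i}p_+\bigl((E^*)^{\boxtimes k}\ox\cK^i\bigr).
\end{equation}

We claim that the subspaces $G'_y\subset G_y\subset\End(L)$ satisfy
\begin{equation}\label{eq:trace}
\tr(G'_y)=0\qquad\text{and}\qquad\mathrm{Id}_L\in G_y .
\end{equation}
By Lemma \ref{lem:h} and Eqn.\ \eqref{eq:almost}, the fiber of
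$h(\tau_{\leq l}\cT)$ at $y$ is $h(\tau_{\leq l}T(\cF_y))$ for each $l$. By
functoriality, $\tr\circ\ev$ on $h(\tau_{\leq i-1}T(\cF_y))$ factors through
$\ev$ on $h(\tau_{\leq i-1}T(\cO_M))$. The latter is zero by the choice of $i$.
This gives the first assertion.

For the second, note that the element $\iota(v)$ of
$h(\tau_{\leq i}T(\cF_y))$ evaluates to $\mathrm{Id}_L$. Its image in
$h(T^i(\cF_y)[-i])$ comes from $h(\cP^i[-i])$. By Lemma \ref{lem:h}(1), its
image in $h((\cT^i)_y[-i])$ therefore comes from
$h(\beta_i^{-1}(\cP^i)[-i])$. By Eqn.\ \eqref{eq:key} and Lemma \ref{lem:van},
its image in $h((\cT^i/\cK^i)_y[-i])$ is zero. Kernels of morphisms of flat
bundles commute with passage to fibers, so $\iota(v)\in F_y$. This proves Eqn.\
\eqref{eq:trace}.

\medskip
\noindent\textit{The composition factors.}
Flat bundles on $Y$ form a Tannakian category, with the fiber at $y$ as fiber
functor. Let ${\mathfrak A}\subset\End(L)$ be the linear span of the Tannaka
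group of $\cV_E$. It is a finite dimensional algebra, whose simple modules
correspond to the composition factors of $\cV_E$. The spaces $G'_y$ and $G_y$
are ${\mathfrak A}$--submodules of $\End(L)$ for left multiplication.

Suppose that some composition factor of $\cV_E$ does not occur in $G/G'$.
Choose an idempotent $\epsilon\in{\mathfrak A}$ which acts as the identity on
the corresponding simple module, and as zero on all the other simple modules.
Then $\epsilon$ annihilates $G_y/G'_y$. Hence
$\epsilon=\epsilon\cdot\mathrm{Id}_L\in G'_y$, and $\tr\epsilon=0$ by Eqn.\
\eqref{eq:trace}. This is impossible for a nonzero idempotent. So every
composition factor of $\cV_E$ occurs in $G/G'$, and the theorem follows from
Eqn.\ \eqref{eq:subq}.
\end{proof}

Let $\Rep$ be the variety of homomorphisms from $\pi_1(X,x_0)$ to $\SL(r,\CC)$
or to $\GL(r,\CC)$, according to the case. It is irreducible, and its quotient
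$\cB$ by conjugation is normal. Let $\cB(Y,m)$ be the variety of semisimple
representations of $\pi_1(Y)$ of dimension $m$. For projective $Y$, monodromy
gives biholomorphisms $\cM\too\cB$ and $\cM(Y,m)\too\cB(Y,m)$; see \cite{Si2}.

\begin{lemma}\label{lem:closed}
Given an integral datum, let $\Gamma\subset\Rep\times\cB(Y,m)$ be the set of
pairs $(\rho,\psi)$ such that $\psi\vert_{Y^o}$ is a direct summand of the
semisimplification of $\VV(\rho)$. Then $\Gamma$ is Zariski closed, and its
projection to $\Rep$ has finite fibers.
\end{lemma}

\begin{proof}
The fibers are finite because $\pi_1(Y^o)$ surjects onto $\pi_1(Y)$.

Let $\rho$ be a point of $\Rep$ with values in a Noetherian $\CC$--algebra. The
compactly supported cohomology of a fiber of $b$, with coefficients in
$\LL\ox a^*\rho^{\boxtimes k}$, is computed by a perfect complex which is
compatible with base change. So $\Rep$ has a stratification such that, on each
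stratum, $\VV(\rho)$ is an algebraic family of representations of $\pi_1(Y^o)$.
The condition defining $\Gamma$ is that $\tr\VV(\rho)-\tr\psi$ be the character
of a representation. Hence $\Gamma$ is constructible.

Let $(\rho,\psi)$ be a $\CC[[t]]$--valued point whose generic point lies in
$\Gamma$, and let $(\rho_0,\psi_0)$ be its closed point. Let $N$ be the
torsionfree quotient of the finitely generated $\CC[[t]]$--module $\VV(\rho)$.
The function $\tr N-\tr\psi$ is a character over the algebraic closure of
$\CC((t))$, and it takes values in $\CC[[t]]$. Traces generate the coordinate
rings of the character varieties of $Y^o$, so its reduction modulo $t$ is a
character as well. Thus $\psi_0$ is a direct summand of the semisimplification
of $N/tN$. Now $N/tN$ is a quotient of $\VV(\rho)/t\VV(\rho)$, which embeds in
$\VV(\rho_0)$. Therefore $(\rho_0,\psi_0)\in\Gamma$, and $\Gamma$ is closed.
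\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
It is clear that (3) implies (2).

Assume (1). Fix $y_0\in Y$. Flat bundles of rank $m$ on $Y$, framed at $y_0$,
have a fine moduli scheme, and $\cM(Y,m)$ is its good quotient by $\GL(m,\CC)$
\cite[\S6]{Si2}. Let $u:M'\too M$ be the pull back of this quotient map by
$\varphi\vert_M$. It is again a good quotient. Let $\cW$ be the universal flat
bundle on $M'\times Y$, and put
\[
\cV\,:=\,\bigl((u\times\mathrm{Id}_Y)_*(\cW\ox\cW_{y_0}^*)\bigr)^{\GL(m,\CC)}.
\]
This is a coherent sheaf on $M\times Y$ with a flat connection along $Y$.

For $E\in M$, the closed orbit in $u^{-1}(E)$ consists of the framings of the
semisimple connection $\varphi(E)$. Taking invariant direct images is exact. So
restriction to this orbit gives a surjection
\[
\cV_E\,\too\,\bigl(\varphi(E)\ox\varphi(E)_{y_0}^*\bigr)^{\operatorname{Aut}
\varphi(E)}\,=\,\bigoplus_\alpha\psi_\alpha\ox(\psi_\alpha)_{y_0}^*\,,
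\]
where $\psi_\alpha$ runs over the distinct irreducible summands of
$\varphi(E)$. Let $\cK$ be the kernel given by Theorem \ref{thm:B} for $\cV$.
For very general $E$, each $\psi_\alpha$ is a composition factor of some
$\cH^jp_+(E^{\boxtimes k}\ox\cK)$.

Let $K$ be the analytic de Rham complex of $\cK$. By Kashiwara's theorem it is
a constructible complex on the projective variety $S\times Y$. The de Rham
functor is exact from holonomic modules to perverse sheaves, and it commutes
with proper direct images. None of these facts requires regularity
\cite[Secs.\ 4.6, 4.7]{HTT}. Choose a stratification of $S\times Y$ by smooth
locally closed subvarieties on which the cohomology sheaves of $K$ are locally
constant. By \cite[Cor.\ 5.1]{Ve}, there is a dense Zariski open subset
$Y^o\subset Y$ over which each stratum is a topologically locally trivial
fibration. Let $Z$ be the disjoint union of the parts of the strata lying over
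$Y^o$. Let $a$ and $b$ be its two projections, and put
\[
\LL\,:=\,\Bigl(\bigoplus_j\cH^j(K)\vert_Z\Bigr)^{\oplus m}.
\]

Filtering $K$ by its cohomology sheaves and by the strata, we see that the
sheaves $R^jp_*(E^{\boxtimes k}\ox K)$ are local systems on $Y^o$, and that
each of their composition factors occurs at least $m$ times in $\VV(E)$. For
very general $E$, the irreducible local systems $\psi_\alpha\vert_{Y^o}$ are
among these factors. Hence $(\rho,\varphi(\rho))\in\Gamma$ for all $\rho$ in a
subset of $\Rep$ which is dense in the classical topology. By Lemma
\ref{lem:closed} and the continuity of $\varphi$, this holds for all $\rho$.
Thus (1) implies (3).

Finally, assume (2), for an integral datum of some order $l$. By the
Riemann--Hilbert correspondence \cite[Ch.\ 7]{HTT}, the constructible complex
$R(a,b)_!\LL$ on $X^l\times Y$ is the de Rham complex of a regular holonomic
complex $\cK$. The modules $\cH^jp_+(E^{\boxtimes l}\ox\cK)$ are regular
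holonomic, and on $Y^o$ their direct sum corresponds to $\VV(E)$. So the
algebraic connection $\varphi(E)$ is a direct sum of composition factors of
these modules.

Choose a countable algebraically closed subfield $F\subset\CC$ over which $X$,
$Y$ and $\cK$ are defined. For $E\in M$, let $F_E\subset\CC$ be the algebraic
closure of the field generated over $F$ by the coordinates of the point $E$.
The connection $E$ and the above modules are defined over $F_E$. So are their
composition factors, because a simple holonomic module over an algebraically
closed field stays simple under extension of that field. Hence $\varphi(E)$ is
a point of $\cM(Y,m)$ over $F_E$.

It follows that the graph of $\varphi\vert_M$ is covered by the countably many
subvarieties of $\cM\times\cM(Y,m)$ which are defined over $F$ and have
dimension at most $2n$. The graph of $\varphi$ is an irreducible closed
analytic subset of dimension $2n$. By the Baire theorem it lies in one of these
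subvarieties. It is then an irreducible component of that subvariety, so it is
algebraic. It projects bijectively onto the normal variety $\cM$. By Zariski's
main theorem, $\varphi$ is a morphism.
\end{proof}

\section{Galois conjugation and variation of the Riemann surfaces}
\label{sec:conj}

Once the maps $a$ and $b$ are given, condition (2) of Theorem \ref{thm:A} is
purely topological. We give two applications of this.

\begin{proof}[Proof of Corollary \ref{cor:C}]
Choose an integral datum $(Z,a,b,\LL)$ which represents $\varphi$, and let
$\Gamma$ be as in Lemma \ref{lem:closed}. The graph of the holomorphic map
$\Rep\too\cB(Y,m)$ induced by $\varphi$ is an irreducible closed analytic
subset of $\Gamma$, and $\dim\Gamma\leq\dim\Rep$. So this graph is an
irreducible component of $\Gamma$. Its image in $\cB\times\cB(Y,m)$ is the
graph of $\varphi$, which is therefore algebraic. Since $\cB$ is normal,
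$\varphi$ is a morphism from $\cB$ to $\cB(Y,m)$.

It follows that $\sigma\circ\varphi\circ\sigma^{-1}$ is a morphism of character
varieties too. In particular, it is holomorphic. The construction in Eqn.\
\eqref{eq:V} commutes with automorphisms of the field of coefficients, so this
map is represented by $(Z,a,b,\sigma(\LL))$. By Theorem \ref{thm:A}, it is a
morphism from $\cM$ to $\cM(Y,m)$.
\end{proof}

Now let $Y$ be a Riemann surface of genus $g'\geq2$, and let $X$ and $Y$ vary
in their Teichm\"uller spaces. The character varieties $\cB$ and $\cB(Y,m)$ do
not change. Fix a holomorphic map $\varphi:\cB\too\cB(Y,m)$. Let
${\mathfrak T}_\varphi$ be the set of pairs $(X,Y)$ of marked Riemann surfaces
for which $\varphi$ is a morphism from $\cM$ to $\cM(Y,m)$. When $\varphi$ is
the identity map of the $\GL(r,\CC)$ character variety, the Torelli theorem of
\cite{BM2} says, in its range, that ${\mathfrak T}_\varphi$ lies over the
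diagonal. For a general $\varphi$ we have the following analog of the
algebraicity of Hodge loci.

\begin{corollary}\label{cor:D}
The image of ${\mathfrak T}_\varphi$ in the product of the moduli spaces of
curves of genera $g$ and $g'$ is a countable union of locally closed algebraic
subvarieties.
\end{corollary}

\begin{proof}
The tuples $(X,Y,Y^o,Z,a,b)$ underlying integral data occur in countably many
algebraic families. Shrinking $Y^o$ does not affect the property of
representing $\varphi$. So, by \cite[Cor.\ 5.1]{Ve} and Noetherian induction,
we may assume that the base $C$ of each family is connected, and that the maps
of total spaces $Z_C\too Y^o_C$ and $Y^o_C\too C$ are topologically locally
trivial.

Suppose that a member of one of these families, together with markings and a
local system $\LL$, represents $\varphi$. Take a path in $C$ starting at this
member. The markings, the local system $\LL$ and each representation $\rho$
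extend uniquely along the path. The sheaf in Eqn.\ \eqref{eq:V} is then a local
system on $Y^o\times[0,1]$. So the datum at the other end of the path also
represents $\varphi$. By Theorem \ref{thm:A}, the image of
${\mathfrak T}_\varphi$ is therefore the union of the images of some of the
countably many varieties $C$. Each of these images is constructible.
\end{proof}

\end{document}
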